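\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide}

\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}
\newtheorem*{main}{Theorem}
\newcommand{\rem}{\noindent{\sc Remark: }}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\wQ}{\widetilde Q}
\newcommand{\wV}{\widetilde V}
\newcommand{\Hlim}{H_{\mathrm{lim}}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}

\title{Hard Lefschetz and the weight-monodromy conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

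\begin{document}
\maketitle
\tableofcontents

\section*{Introduction}

We will deduce the weight-monodromy conjecture from the hard Lefschetz theorem for the generic fibre, provided that a certain Laplacian has no nontrivial nilpotent Jordan block on the strata of the \emph{singular locus} of the special fibre. The argument applies to $p$-adic and $\ell$-adic cohomology in every dimension. It assumes no form of the standard conjectures, and nothing about the irreducible components themselves. In particular, it proves the conjecture for every Frobenius eigenvalue which is not repeated in the primitive cohomology of these strata.

Cycle classes and Gysin maps in rigid cohomology obey the same formalism as in \'etale cohomology \cite{Pet}. For a semistable family, the Gysin and restriction maps between the strata of the special fibre make up the differential of the weight spectral sequence. The formalism does not tell us whether the monodromy is as large as the weights allow, nor whether the rigid cohomology of the singular fibre accounts for all the invariant cycles. The weight-monodromy conjecture predicts both.

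The conjecture is known in equal characteristic \cite{Del,Ito1}. In mixed characteristic the known cases include surfaces \cite{RZ,Mok,Nak1}, $p$-adically uniformized varieties \cite{Ito2} and complete intersections in toric varieties \cite{Sch,BKV}. Recent preprints treat hyper-K\"ahler varieties \cite{IZ} and special fibres which lift to characteristic zero with their strata \cite{Nak2}.

The closest work to ours is that of M.~Saito \cite{Sai2}. He uses hard Lefschetz for the generic fibre to reduce the conjecture to the nondegeneracy of certain pairings, and he obtains this nondegeneracy from the standard conjectures. As in the complex case \cite{Sai1,GN}, where the Laplacian already appears, the decisive input is then the positivity of the Hodge--Riemann form. We replace it by the fact that a hypersurface of $\PP^3$ meets every complete curve.

\medskip

Let $K$ be a finite extension of $\Q_p$ with residue field $k=\mathbb F_q$. Let $\cX$ be a projective strictly semistable $\cO_K$-scheme of relative dimension $n$, with an ample line bundle $\cL$. We write $Y$ for the special fibre and $Y^{(m)}$ for the disjoint union of the intersections of $m+1$ distinct components of $Y$. Thus the $Y^{(m)}$ with $m\geq1$ are the strata of the singular locus. Let $P^w(Y^{(m)})$ be the primitive part of the rigid (resp.\ $\ell$-adic) cohomology of degree $w$. Let $\Hlim^\nu$ be the Hyodo--Kato cohomology of $\cX$ (resp.\ the $\ell$-adic cohomology of its geometric generic fibre), with monodromy operator $N$ and Frobenius $F$.

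For a Weil number $\varepsilon$ of weight $0$, consider the following assertion.
\begin{quote}
$(\mathrm{WM}_\varepsilon)$ For all $\nu$ and all $j\geq 0$, the operator $N^j$ maps the generalized eigenspace of $F$ in $\Hlim^\nu$ for $\varepsilon q^{(\nu+j)/2}$ isomorphically onto the one for $\varepsilon q^{(\nu-j)/2}$.
\end{quote}
The weight-monodromy conjecture for $\cX$ says that $(\mathrm{WM}_\varepsilon)$ holds for every $\varepsilon$. We denote by $P^w(Y^{(m)})_\varepsilon$ the generalized eigenspace of $F$ for $\varepsilon q^{w/2}$. The Laplacian $\Delta$, defined in \ref{ss:lap}, is an endomorphism of each of these spaces.

\begin{main}
In both cohomology theories, the following statements hold.
\begin{enumerate}
\item {\bf (criterion)} If $\ker\Delta=\ker\Delta^2$ on $P^w(Y^{(m)})_\varepsilon$ for all $m\geq1$ and $w\geq2$, then $(\mathrm{WM}_\varepsilon)$ is true.
\item {\bf (multiplicity one)} If $\dim P^w(Y^{(m)})_\varepsilon\leq1$ for all $m\geq1$ and $w\geq2$, then $(\mathrm{WM}_\varepsilon)$ is true.
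\item {\bf (weight-monodromy)} If, for all $m\geq1$ and $w\geq2$, the characteristic polynomial of $F$ on $P^w(Y^{(m)})$ has no multiple root, then the weight-monodromy conjecture holds for $\cX$.
\end{enumerate}
\end{main}

We do not prove the conjecture in general. The example in \ref{ss:ex} shows that the hypothesis of (1) cannot be removed by linear algebra alone.

The first section reduces the theorem to two statements. The main one, proved in Section~\ref{s:transfer}, transfers the Lefschetz property from one operator to another. We turn the $E_1$-term into a complex of sheaves on a quadric threefold. Hard Lefschetz and weight-monodromy then express the triviality of one vector bundle on two different families of lines. The construction is modelled on that of Bernstein, Gelfand and Gelfand \cite{BGG}, and we use the classical divisor of jumping lines \cite{Bar}.

The second statement, proved in Section~\ref{s:low}, disposes of the degrees $w\leq1$. We end with some consequences: the invariant cycle theorem for rigid cohomology, and a criterion in terms of geometric monodromy.

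\medskip
\noindent{\sc Notation: } Coefficients are extended to an algebraic closure $E$ of $W(k)[1/p]$ (resp.\ of $\Q_\ell$, $\ell\neq p$), in which we fix $q^{1/2}$. The operator $F$ is the $k$-linear Frobenius (resp.\ a lift of the geometric Frobenius). We write $\PP(U)$ for the space of lines in a vector space $U$.

\section{Proof of the theorem}

We first recall the weight spectral sequence and define the Laplacian. We then derive the theorem from Theorem~\ref{transfer} and Proposition~\ref{low}, whose proofs occupy the next two sections.

\subsection{Reminders on the weight spectral sequence}\label{ss:ws}

An operator $L$ of degree $2$ on a finite-dimensional graded space $M$ is called \emph{Lefschetz} if $L^i:M^{-i}\to M^i$ is bijective for all $i\geq0$.

\begin{defi}
A \emph{Lefschetz complex} is a finite-dimensional bigraded $E$-vector space $V=\bigoplus V^{i,j}$ with commuting endomorphisms $L$, $N$, $d$ of bidegrees $(2,0)$, $(0,2)$, $(1,1)$, such that $d^2=0$, $L$ is Lefschetz for the first grading and $N$ is Lefschetz for the second.
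\end{defi}

The cohomology $H(V)=\ker d/\operatorname{im}d$ is bigraded and inherits $L$ and $N$. They need not be Lefschetz on it.

Let $r:H^w(Y^{(m)})\to H^w(Y^{(m+1)})$ be the alternating sum of the restriction maps, and let $g:H^w(Y^{(m+1)})\to H^{w+2}(Y^{(m)})(1)$ be that of the Gysin maps. Up to sign, they are transposes of one another for Poincar\'e duality. Both commute with the cup product $L$ by $c_1(\cL)$. Put
$$V^{i,j}=\bigoplus_{m\geq|j|,\ m\equiv j\ (2)}H^{n-m+i}(Y^{(m)})\Bigl(\frac{j-m}{2}\Bigr).$$
This is the term $E_1^{j,\,n+i-j}$ of the weight spectral sequence, which converges to $\Hlim^{n+i}$. We use the following known facts. See \cite{RZ,TSai,Sai2} in the $\ell$-adic case, \cite{Mok,Nak1} in the $p$-adic case, and \cite{Ach} for a uniform account.

\begin{enumerate}
\item[(a)] The components of the differential $d$ are the maps $\pm r$ and $\pm g$ between the summands of $V^{i,j}$ and those of $V^{i+1,j+1}$. The operators $N$ and $c_1(\cL)\cup{-}$ on the abutment are induced by operators $N$ and $L$ on $V$. The first is, up to sign, the identity between summands with the same $m$. With suitable sign conventions, $L$, $N$ and $d$ commute.
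\item[(b)] Hard Lefschetz holds for the strata, and $V^{i,j}$ is pure of weight $n+i-j$ \cite{Del,KM}. Hence $V$ is a Lefschetz complex, the spectral sequence degenerates at $E_2$, and $H^{i,j}(V)$ is the part of weight $n+i-j$ of $\Hlim^{n+i}$.
\item[(c)] The map $c_1(\cL)^i:\Hlim^{n-i}\to\Hlim^{n+i}(i)$ is bijective. This is hard Lefschetz for the generic fibre. In the $p$-adic case one transports it by the comparison isomorphisms, which respect cup products and first Chern classes \cite{HK,Tsu}.
\end{enumerate}

The isomorphism in (c) commutes with $F$, so it respects weights. Therefore \emph{$L$ is Lefschetz on $H(V)$.}

The operator equal to $q^{-(n+i-j)/2}F$ on $V^{i,j}$ commutes with $L$, $N$ and $d$. Its generalized eigenspaces give a decomposition $V=\bigoplus_\varepsilon V_\varepsilon$ into Lefschetz complexes. By (b), \emph{$(\mathrm{WM}_\varepsilon)$ says exactly that $N$ is Lefschetz on $H(V_\varepsilon)$.}

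\subsection{The Laplacian}\label{ss:lap}

Let $A$ and $B$ be planes with bases $a_\pm$ and $b_\pm$, and put $G=\SL(A)\times\SL(B)$. We give $a_\pm$ the bidegree $(\pm1,0)$ and $b_\pm$ the bidegree $(0,\pm1)$, and we set $La_-=a_+$ and $Nb_-=b_+$. Every Lefschetz complex $V$ carries a unique action of $G$ for which the bigrading is the weight decomposition and $L$, $N$ are the raising operators.

On $U=A\otimes B$ we have the nondegenerate $G$-invariant quadratic form
$$\det\Bigl(\sum u_{\pm\pm}\,a_\pm\otimes b_\pm\Bigr)=u_{++}u_{--}-u_{+-}u_{-+}.$$
Its nonzero isotropic vectors are the decomposable tensors, and they form one $G$-orbit.

\begin{lemma}\label{cliff}
Let $V$ be a Lefschetz complex. There is a unique $G$-linear map $\rho:U\to\End(V)$ with $\rho(a_+\otimes b_+)=d$. There is a unique endomorphism $\Delta$ of $V$ such that
$$\rho(u)^2=\det(u)\,\Delta\qquad(u\in U).$$
It commutes with $G$ and with $\rho(U)$. Moreover $\Delta=d\delta+\delta d$, where $\delta=\rho(a_-\otimes b_-)$.
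\end{lemma}

\begin{proof}
In $\End(V)$ the vector $d$ has weight $(1,1)$ and is killed by both raising operators. This gives $\rho$. The quadratic map $u\mapsto\rho(u)^2$ is equivariant and vanishes at $a_+\otimes b_+$, so it vanishes on the cone $\det=0$. Each of its matrix coefficients is thus a multiple of the irreducible form $\det$. This gives $\Delta$, which is invariant because $\det$ is. For $\det(u)\neq0$ it is a multiple of $\rho(u)^2$ and commutes with $\rho(u)$, and such $u$ span $U$. The last formula is the case $u=a_+\otimes b_++a_-\otimes b_-$.
\end{proof}

We call $\Delta$ the \emph{Laplacian} of $V$. An endomorphism of bidegree $(0,0)$ which commutes with $L$, $N$ and $d$ commutes with $G$, hence with $\Delta$.

For the complex of \ref{ss:ws}, the Lefschetz decomposition of the strata gives
\begin{equation}\label{dec}
V=\bigoplus_{m\geq0}\ \bigoplus_{0\leq w\leq n-m}P^w(Y^{(m)})\otimes\Sym^{n-m-w}A\otimes\Sym^mB .
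\end{equation}
This is the isotypic decomposition under $G$. So $\Delta$ acts through an endomorphism of each $P^w(Y^{(m)})$, again written $\Delta$, which commutes with $F$. Note that the part of $V$ on which $\SL(B)$ acts trivially is the contribution of $Y^{(0)}$.

\subsection{Reduction to two statements}

\begin{theo}[Transfer of the Lefschetz property]\label{transfer}
Let $V$ be a Lefschetz complex such that $\ker\Delta=\ker\Delta^2$ on every nontrivial $\SL(B)$-isotypic component of $V$. If $L$ is Lefschetz on $H(V)$, then so is $N$.
\end{theo}

\begin{prop}\label{low}
For $w\leq1$ and every $m$, the Laplacian is semisimple on $P^w(Y^{(m)})$.
\end{prop}

Let us deduce the theorem of the introduction. Under the hypothesis of (1), Proposition~\ref{low} shows that $\ker\Delta=\ker\Delta^2$ on $P^w(Y^{(m)})_\varepsilon$ for all $m\geq1$ and all $w$. By \eqref{dec}, the complex $V_\varepsilon$ satisfies the hypothesis of Theorem~\ref{transfer}. We saw that $L$ is Lefschetz on $H(V)$, hence on its direct summand $H(V_\varepsilon)$. So $N$ is Lefschetz on $H(V_\varepsilon)$, which is $(\mathrm{WM}_\varepsilon)$.

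An endomorphism of a space of dimension at most $1$ is semisimple, so (1) implies (2). Applying (2) to every $\varepsilon$ gives (3). \qed

\subsection{A remark on the hypothesis}\label{ss:ex}

Theorem~\ref{transfer} is false for general Lefschetz complexes. Take $V=B\oplus A\oplus B$ and
$$d(x,y,z)=\bigl(0,\ \langle b_+,x\rangle a_+,\ \langle a_+,y\rangle b_+\bigr),$$
where the brackets are the invariant symplectic forms. The cohomology has as a basis the classes of $(b_+,0,0)$ and $(0,0,b_-)$, of bidegrees $(0,1)$ and $(0,-1)$. Thus $L$ is Lefschetz on it, whereas $N$ acts by zero. Here $\Delta$ maps the first copy of $B$ isomorphically onto the second, and $\Delta^2=0$. The method therefore stops at multiplicity two. I do not know how to exclude such a summand in the geometric situation.

\section{Transfer of the Lefschetz property}\label{s:transfer}

We now prove Theorem~\ref{transfer}. All varieties in this section are over $E$.

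\subsection{A vector bundle on a quadric surface}

Let $V$ be a Lefschetz complex, and let
$$Q=\PP(A)\times\PP(B)\subset\PP(U)$$
be the quadric $\det=0$. The two lines of $Q$ through $o=([a_+],[b_+])$ are
$$\alpha=\PP(A)\times\{[b_+]\},\qquad \beta=\{[a_+]\}\times\PP(B).$$
The group $G$ acts transitively on $Q$. So every $G$-equivariant coherent sheaf on $Q$ is locally free, and exact sequences of such sheaves stay exact on $\alpha$, on $\beta$ and at $o$.

By Lemma~\ref{cliff}, $\rho$ defines an equivariant complex
$$V\otimes\cO_Q(-1)\longrightarrow V\otimes\cO_Q\longrightarrow V\otimes\cO_Q(1).$$
Let $\cE$ be its middle cohomology. It is a vector bundle whose fibre at $o$ is $H(V)$. The Lie algebra of the stabilizer of $o$ acts on this fibre through the two gradings and the operators $L$ and $N$.

\begin{lemma}\label{lines}
The operator $L$ (resp.\ $N$) is Lefschetz on $H(V)$ if and only if the bundle $\cE|_\alpha$ (resp.\ $\cE|_\beta$) is trivial.
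\end{lemma}

\begin{proof}
By symmetry it is enough to treat $L$. The bundle $\cE|_\alpha$ is the $\SL(A)$-homogeneous bundle attached to the representation $H(V)$ of the stabilizer of $[a_+]$. Let $\chi$ be the character by which this stabilizer acts on $a_+$. The line bundle attached to $\chi$ is $\cO(-1)$.

As a graded $E[L]$-module, $H(V)$ is a direct sum of Jordan strings. A string occupying the degrees $c-e,c-e+2,\dots,c+e$ is the representation $\Sym^eA\otimes\chi^c$, and it gives the bundle $\cO(-c)^{e+1}$. So $\cE|_\alpha$ is trivial if and only if $c=0$ for every string. This is the Lefschetz property.
\end{proof}

\subsection{Lines on a quadric threefold}

The lines $\alpha$ and $\beta$ cannot be deformed into one another inside $Q$, but they can inside the smooth quadric
$$\wQ=\{\det(u)=s^2\}\subset\PP(U\oplus E).$$
We identify $Q$ with the hyperplane section $s=0$. The group $G$, acting trivially on the coordinate $s$, has two orbits on $\wQ$. One is $Q$, and the other is $\{\det(u)=1\}\simeq\SL_2$.

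\begin{lemma}\label{jump}
Let $\cF$ be a $G$-equivariant vector bundle on $\wQ$. If $\cF|_\alpha$ is trivial, then $\cF$ is trivial on every line of $\wQ$.
\end{lemma}

\begin{proof}
Recall that the variety of lines on a smooth quadric threefold is $\PP^3$. Since it is connected, $\cF$ has degree $0$ on every line $\lambda$. Hence $\chi(\cF(-1)|_\lambda)=0$, and $\cF|_\lambda$ is trivial if and only if $\cF(-1)|_\lambda$ has no cohomology.

Locally on $\PP^3$, this cohomology is computed by a two-term complex of vector bundles, whose formation commutes with base change. The two terms have the same rank. The set $J$ of lines on which $\cF$ is not trivial is thus locally the zero set of a determinant. So $J$ is empty, or a hypersurface, or all of $\PP^3$.

The lines $\PP(A)\times\{b\}$, for $b\in\PP(B)$, form a complete curve in $\PP^3$. They are translates of $\alpha$, so this curve does not meet $J$. Therefore $J$ is empty.
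\end{proof}

\subsection{Extension of the complex}\label{ss:ext}

From now on $V$ satisfies the hypotheses of Theorem~\ref{transfer}. It is the direct sum of the generalized eigenspaces of $\Delta$, which are Lefschetz complexes. Where $\Delta$ is invertible, $\Delta^{-1}\delta$ is a contracting homotopy. We may therefore assume that $\Delta$ is nilpotent.

The hypothesis now says that $\Delta$ vanishes on the nontrivial $\SL(B)$-isotypic components. Hence $\SL(B)$ acts trivially on the $G$-submodule
$$T=\Delta(V).$$
The span of $\rho(U)T$ is contained in $T$. It is also a quotient of $U\otimes T$, which is a sum of copies of $B$ as an $\SL(B)$-module. So it is zero. Since $\Delta$ commutes with $\rho(U)$ and is of the form $\rho(u)^2$, we obtain
\begin{equation}\label{van}
\rho(u)T=0,\qquad \Delta\rho(u)=0,\qquad \Delta T=0\qquad(u\in U).
\end{equation}

Put $\wV=V\oplus T$. For $(u,s)\in U\oplus E$, define an endomorphism of $\wV$ by
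$$D(u,s)(x,t)=\bigl(\rho(u)x+st,\ -s\Delta x\bigr).$$
By \eqref{van} we have
$$D(u,s)^2(x,t)=\bigl((\det(u)-s^2)\Delta x,\ 0\bigr).$$
Thus $D$ makes the sheaves $C^e=\wV\otimes\cO_{\wQ}(e)$, $e\in\mathbb Z$, into a complex $C$ on $\wQ$. We put $\cH=\cH^0(C)$, so that $\cH^e(C)=\cH(e)$.

Let $\sigma$ be the involution acting by $(u,s)\mapsto(u,-s)$ on $U\oplus E$ and by $(x,t)\mapsto(x,-t)$ on $\wV$. We have $\sigma D(u,s)=D(u,-s)\sigma$. So $C$ and $\cH$ are equivariant under $G\times\langle\sigma\rangle$. As $\sigma$ fixes $Q$ pointwise, an equivariant sheaf $\mathcal M$ on $Q$ splits into eigensheaves $\mathcal M^+\oplus\mathcal M^-$.

On $Q$ the differential of $C$ is $\rho(u)\oplus0$. For $\cH_Q=\cH^0(C|_Q)$ this gives
\begin{equation}\label{pm}
\cH_Q^+=\cE,\qquad \cH_Q^-=T\otimes\cO_Q .
\end{equation}

Let $\cT$ be the torsion subsheaf of $\cH$, and let $\cF=\cH/\cT$. The support of $\cT$ is a proper $G$-stable closed subset, so it lies in $Q$. The locus where $\cF$ is not locally free is $G$-stable, closed and of codimension at least $2$, so it is empty. We write $\cT[s]$ for the kernel of $s:\cT\to\cT(1)$, and $\mathrm{sgn}$ for the nontrivial character of $\langle\sigma\rangle$.

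\begin{lemma}\label{filt}
The bundle $\cH_Q$ has an equivariant increasing filtration whose successive quotients are, in this order,
$$\cT|_Q,\qquad \cF|_Q,\qquad \cT[s]\otimes\mathrm{sgn}.$$
\end{lemma}

\begin{proof}
The section $s$ of $\cO(1)$ is fixed by $G$ and changes sign under $\sigma$. So we have an equivariant exact sequence of complexes
$$0\longrightarrow C(-1)\otimes\mathrm{sgn}\overset{s}{\longrightarrow}C\longrightarrow C|_Q\longrightarrow0 .$$
Since $\cH^1(C(-1))=\cH$, its cohomology sequence gives
$$0\longrightarrow\cH|_Q\longrightarrow\cH_Q\longrightarrow\ker\bigl(s:\cH\to\cH(1)\bigr)\otimes\mathrm{sgn}\longrightarrow0 .$$
As $\cF$ is locally free, the kernel on the right is $\cT[s]$, and $\cH|_Q$ is an extension of $\cF|_Q$ by $\cT|_Q$.
\end{proof}

\subsection{End of the proof}

We now use the assumption that $L$ is Lefschetz on $H(V)$.

\begin{lemma}\label{tors}
The sheaf $\cT$ is killed by $s$, and $\cF|_\alpha$ is trivial.
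\end{lemma}

\begin{proof}
By Lemma~\ref{lines} and \eqref{pm}, the bundle $\cH_Q|_\alpha$ is trivial.

By d\'evissage, a coherent sheaf $\mathcal M$ on $\wQ$ with support in $Q$ has a class in $K_0(Q)$. Let $\rk\mathcal M$ be the rank of this class and $\deg\mathcal M$ its degree on $\alpha$. Both are additive, and $\deg\mathcal M(1)=\deg\mathcal M+\rk\mathcal M$. The exact sequence
$$0\longrightarrow\cT[s]\longrightarrow\cT\overset{s}{\longrightarrow}\cT(1)\longrightarrow\cT|_Q(1)\longrightarrow0$$
therefore gives
$$\deg\cT|_Q-\deg\cT[s]=\rk\cT-\rk\cT|_Q\ \geq0 .$$
By Lemma~\ref{filt}, $\cT|_Q$ is a subbundle of $\cH_Q$ and $\cT[s]$ is a quotient of it. Hence $\deg\cT|_Q\leq0\leq\deg\cT[s]$. It follows that both degrees vanish and that $\rk\cT=\rk\cT|_Q$.

Let $\mathcal I$ be the ideal of $Q$. The sheaves $\mathcal I^e\cT/\mathcal I^{e+1}\cT$ are equivariant, hence locally free on $Q$. For $e\geq1$ they have rank $0$ by what precedes, so they vanish. Since a power of $\mathcal I$ kills $\cT$, we get $\mathcal I\cT=0$.

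On $\PP^1$, a subbundle or a quotient of degree $0$ of a trivial bundle is trivial. The kernel and the cokernel of a map of trivial bundles are trivial as well. So the two extreme quotients in Lemma~\ref{filt} are trivial on $\alpha$, and then so is the middle one.
\end{proof}

By Lemmas~\ref{tors} and~\ref{jump}, the bundle $\cF|_\beta$ is trivial. Its direct summand $(\cF|_Q)^+|_\beta$ is therefore trivial too.

Moreover $\cT=\cT|_Q=\cT[s]$ is a vector bundle on $Q$. Taking eigensheaves of $\sigma$ in Lemma~\ref{filt} and using \eqref{pm}, we find two $G$-equivariant filtrations:
$$\begin{array}{ccc}
\cE&\text{has successive quotients}&\cT^+,\quad(\cF|_Q)^+,\quad\cT^-;\\[2pt]
T\otimes\cO_Q&\text{has successive quotients}&\cT^-,\quad(\cF|_Q)^-,\quad\cT^+.
\end{array}$$
The second shows that the fibres of $\cT^+$ and $\cT^-$ at $o$ are subquotients of $T$. Since $\SL(B)$ acts trivially on $T$, the stabilizer of $[b_+]$ in $\SL(B)$ acts trivially on these fibres. The $\SL(B)$-homogeneous bundles $\cT^\pm|_\beta$ are thus trivial.

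The first filtration now exhibits $\cE|_\beta$ as a successive extension of trivial bundles. As $H^1(\PP^1,\cO)=0$, it is trivial. By Lemma~\ref{lines}, $N$ is Lefschetz on $H(V)$. This proves Theorem~\ref{transfer}. \qed

\section{The Laplacian in degrees $0$ and $1$}\label{s:low}

We return to the complex of \ref{ss:ws} and prove Proposition~\ref{low}. The statement is geometric. So we may enlarge $k$, assume that the components of the strata are geometrically connected, and omit Tate twists. Correspondences have rational coefficients.

\subsection{A formula for the Laplacian}

On $P=P^w(Y^{(m)})$ we have the nondegenerate form
$$\langle x,y\rangle=\tr(L^ax\cup y),\qquad a=n-m-w.$$
We denote adjoints for these forms by $\dagger$. We call $P'=P^{w'}(Y^{(m')})$ a \emph{neighbour} of $P$ if $m'=m\pm1$ and $a'=a\pm1$, the two signs being independent. In that case $w'\in\{w-2,w,w+2\}$.

The Lefschetz decomposition cuts $r$ and $g$ into blocks $L^eP\to L^{e'}P'$. We regard these blocks as maps $P\to P'$.

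\begin{lemma}\label{formula}
On $P$ we have $\Delta=\sum_{P'}c_{P'}\,f_{P'}^\dagger f_{P'}$. Here $P'$ runs over the neighbours of $P$, each $c_{P'}$ is rational, and $f_{P'}:P\to P'$ is a block of $r$ or of $g$.
\end{lemma}

\begin{proof}
By the Clebsch--Gordan formula, the space of $G$-linear maps
$$U\otimes\Sym^aA\otimes\Sym^mB\longrightarrow\Sym^{a'}A\otimes\Sym^{m'}B$$
is zero unless $P'$ is a neighbour of $P$. In that case it is spanned by one map $\kappa$, defined over $\Q$. The corresponding component of $\rho$ in \eqref{dec} is thus $h_{P',P}\otimes\kappa$ for some $h_{P',P}:P\to P'$.

Use the rational bases obtained by applying monomials in $L$ and $N$ to lowest weight vectors. Every block $P\to P'$ of $d$ is then a rational multiple of $h_{P',P}$. Since $a_+\otimes b_+$ generates $U$, at least one of these rational coefficients is nonzero. By \ref{ss:ws}(a), the nonzero blocks of $d$ are, up to sign, exactly the nonzero blocks of $r$ and $g$. So $h_{P',P}$ is a rational multiple of a block $f_{P'}$, and all the blocks $P\to P'$ are rational multiples of $f_{P'}$.

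In the same way, $h_{P,P'}$ is a rational multiple of a block $P'\to P$. As $r$ and $g$ are transposes up to sign, this block is, up to sign, the adjoint of a block $P\to P'$. Hence $h_{P,P'}\in\Q\,f_{P'}^\dagger$.

Finally, take a diagonal matrix coefficient in $\Delta=d\delta+\delta d$. It expresses $\Delta|_P$ as a rational combination of the maps $h_{P,P'}h_{P',P}$.
\end{proof}

\subsection{Semisimplicity}

Let $Z$ be smooth, projective and polarized, of pure dimension $e$, and let $w\leq\min(1,e)$. Then $P^w(Z)=H^w(Z)$. We need two classical facts; see \cite[Appendix to \S2]{Kle}. They are used for a similar purpose in \cite[\S3]{Ach}.
\begin{enumerate}
\item[(i)] The inverse of $L^{e-w}:H^w(Z)\to H^{2e-w}(Z)$ is induced by a correspondence.
\item[(ii)] The endomorphisms of $H^w(Z)$ induced by correspondences form a finite-dimensional $\Q$-algebra $R$, and $\operatorname{Tr}(f^\dagger f)$ is a positive rational number for every nonzero $f\in R$.
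\end{enumerate}
For $w=0$ they follow from the positivity of the degrees of the components. For $w=1$ the algebra $R$ is the endomorphism algebra of the Picard variety, and (ii) is the positivity of the Rosati involution.

\begin{proof}[Proof of Proposition~\ref{low}]
Let $P=H^w(Y^{(m)})$ with $w\leq1$. We first show that each term $f^\dagger f$ of Lemma~\ref{formula} lies in $R$. If $f:P\to P'$ is induced by a correspondence with transpose ${}^tf$, then
$$f^\dagger f=\pm(L^a)^{-1}\circ{}^tf\circ L^{a'}\circ f,$$
which lies in $R$ by (i). So it is enough to check that the blocks $f$ are induced by correspondences. Since $w-2<0$, there are at most three neighbours.
\begin{itemize}
\item If $P'=H^w(Y^{(m+1)})$, the blocks are $r$ and $0$.
\item If $P'=H^w(Y^{(m-1)})$, the blocks are $\pm r^\dagger$ and $0$, and we apply (i).
\item Let $P'=P^{w+2}(Y^{(m-1)})$, so that $a\geq1$. For $x\in P$ write $gx=g_0x+Lg_1x$, with $g_0x\in P'$ and $g_1x\in H^w(Y^{(m-1)})$. The blocks are $g_0$ and $0$. As $L^a$ kills $P'$, we have $g_1=(L^{a+1})^{-1}L^ag$. By (i), $g_1$ is induced by a correspondence, and hence so is $g_0=g-Lg_1$.
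\end{itemize}
Thus $\Delta|_P$ is a self-adjoint element of $R$, and every element of $\Q[\Delta|_P]$ is self-adjoint. A nilpotent element $f$ of this algebra satisfies $\operatorname{Tr}(f^\dagger f)=\operatorname{Tr}(f^2)=0$, so it vanishes by (ii). The finite-dimensional algebra $\Q[\Delta|_P]$ is therefore reduced, and $\Delta|_P$ is semisimple.
\end{proof}

\section{Applications}

We keep the notation of the introduction.

\subsection{Strata with little primitive cohomology}

\begin{coro}
Suppose that the strata $Y^{(m)}$ with $m\geq1$ have no primitive cohomology in degrees $\geq2$. Then the $p$-adic and $\ell$-adic weight-monodromy conjectures hold for $\cX$, whatever the components of $Y$ are.
\end{coro}

\begin{proof}
The hypothesis of part (3) of the theorem is empty.
\end{proof}

\rem For $n\leq2$ this condition always holds. We recover the theorem of \cite{RZ,Mok,Nak1} for projective models, without applying the Hodge index theorem to the components of $Y$.

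\subsection{Special fibres which move}

Frobenius may be replaced by other symmetries of the strata. Let $S$ be a smooth geometrically connected $k$-variety. Let $\mathcal Y\to S$ be a polarized projective family whose fibre at a point of $S(k)$ is $(Y,\cL|_Y)$. Assume that $\mathcal Y$ is a union of closed subschemes which restrict to the components of $Y$, and that these subschemes and all their intersections are smooth over $S$. We do not require the other fibres to be smoothable.

\begin{coro}
Suppose that, for all $m\geq1$ and $w\geq2$, no irreducible representation of $\pi_1(S_{\bar k})$ occurs twice in the $\ell$-adic space $P^w(Y^{(m)})$. Then the $\ell$-adic weight-monodromy conjecture holds for $\cX$.
\end{coro}

\begin{proof}
The group $\pi_1(S_{\bar k})$ acts semisimply on the cohomology of the strata \cite[3.4.1]{Del}. It commutes with $r$, $g$ and $L$. So it acts on the Lefschetz complex $V$ and commutes with $\Delta$. By Schur's lemma, $\Delta$ is a scalar on each irreducible summand of the spaces in question, and it is therefore semisimple on them. Part (1) of the theorem applies to every $\varepsilon$.
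\end{proof}

\subsection{Invariant cycles in rigid cohomology}

\begin{coro}
Suppose that Frobenius has no multiple eigenvalue on any of the spaces $P^w(Y^{(m)})$ with $m\geq1$ and $w\geq2$. Then, for every $\nu$, the sequence
$$H^\nu_{\mathrm{rig}}(Y)\longrightarrow H^\nu_{\mathrm{HK}}(\cX)\overset{N}{\longrightarrow}H^\nu_{\mathrm{HK}}(\cX)(-1)$$
is exact.
\end{coro}

\begin{proof}
Chiarellotto \cite{Chi} showed that this sequence is exact whenever the $p$-adic weight-monodromy conjecture holds for $\cX$. We conclude by part (3) of the theorem.
\end{proof}

\rem For the same reason, the Clemens--Schmid complexes of \cite{BGV} are exact under this hypothesis.

\begin{thebibliography}{99}

\bibitem{Ach} P.~Achinger, \emph{Hodge symmetry for rigid varieties via log hard Lefschetz}, arXiv:2005.02246.

\bibitem{Bar} W.~Barth, \emph{Some properties of stable rank-2 vector bundles on $\PP_n$}, Math. Ann. 226 (1977).

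\bibitem{BGG} I.~N.~Bernstein, I.~M.~Gelfand and S.~I.~Gelfand, \emph{Algebraic vector bundles on $\PP^n$ and problems of linear algebra}, Funct. Anal. Appl. 12 (1978).

\bibitem{BGV} F.~Binda, M.~Gallauer and A.~Vezzani, \emph{Motivic monodromy and $p$-adic cohomology theories}, arXiv:2306.05099.

\bibitem{BKV} F.~Binda, H.~Kato and A.~Vezzani, \emph{On the $p$-adic weight-monodromy conjecture for complete intersections in toric varieties}, arXiv:2207.00369.

\bibitem{Chi} B.~Chiarellotto, \emph{Rigid cohomology and invariant cycles for a semistable log scheme}, Duke Math. J. 97 (1999).

\bibitem{Del} P.~Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).

\bibitem{GN} F.~Guill\'en and V.~Navarro Aznar, \emph{Sur le th\'eor\`eme local des cycles invariants}, Duke Math. J. 61 (1990).

\bibitem{HK} O.~Hyodo and K.~Kato, \emph{Semi-stable reduction and crystalline cohomology with logarithmic poles}, Ast\'erisque 223 (1994).

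\bibitem{IZ} K.~Ito and H.~Zou, \emph{Semisimplicity, purity and Mumford--Tate conjecture for hyper-K\"ahler varieties}, arXiv:2610.07890.

\bibitem{Ito1} T.~Ito, \emph{Weight-monodromy conjecture over equal characteristic local fields}, Amer. J. Math. 127 (2005).

\bibitem{Ito2} T.~Ito, \emph{Weight-monodromy conjecture for $p$-adically uniformized varieties}, Invent. Math. 159 (2005).

\bibitem{KM} N.~Katz and W.~Messing, \emph{Some consequences of the Riemann hypothesis for varieties over finite fields}, Invent. Math. 23 (1974).

\bibitem{Kle} S.~Kleiman, \emph{Algebraic cycles and the Weil conjectures}, in Dix expos\'es sur la cohomologie des sch\'emas, North-Holland, 1968.

\bibitem{Mok} A.~Mokrane, \emph{La suite spectrale des poids en cohomologie de Hyodo--Kato}, Duke Math. J. 72 (1993).

\bibitem{Nak1} Y.~Nakkajima, \emph{$p$-adic weight spectral sequences of log varieties}, J. Math. Sci. Univ. Tokyo 12 (2005).

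\bibitem{Nak2} Y.~Nakkajima, \emph{A wide class of new examples where the monodromy-weight conjecture holds}, arXiv:2612.24613.

\bibitem{Pet} D.~Petrequin, \emph{Classes de cycles en cohomologie rigide}, arXiv preprint, 2001.

\bibitem{RZ} M.~Rapoport and Th.~Zink, \emph{\"Uber die lokale Zetafunktion von Shimuravariet\"aten. Monodromiefiltration und verschwindende Zyklen in ungleicher Charakteristik}, Invent. Math. 68 (1982).

\bibitem{Sai1} M.~Saito, \emph{Modules de Hodge polarisables}, Publ. RIMS 24 (1988).

\bibitem{Sai2} M.~Saito, \emph{Monodromy filtration and positivity}, arXiv:math/0006162.

\bibitem{TSai} T.~Saito, \emph{Weight spectral sequences and independence of $\ell$}, J. Inst. Math. Jussieu 2 (2003).

\bibitem{Sch} P.~Scholze, \emph{Perfectoid spaces}, Publ. Math. IH\'ES 116 (2012).

\bibitem{Tsu} T.~Tsuji, \emph{$p$-adic \'etale cohomology and crystalline cohomology in the semi-stable reduction case}, Invent. Math. 137 (1999).

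\end{thebibliography}

\end{document}
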